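\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Claim}{Claim}[Theorem]
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\Qb}{\overline{\QQ}}
\newcommand{\ov}{\overline}
\newcommand{\hh}{\hat{h}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\trdeg}{\operatorname{tr.deg}}
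\begin{document}

\title[Bogomolov's conjecture modulo algebraic subgroups]
{Bogomolov's conjecture modulo algebraic subgroups
over finitely generated fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Moriwaki proved Bogomolov's conjecture for his arithmetic height on an
abelian variety over a finitely generated field over $\QQ$. We replace
the torsion points in his theorem by the union of all algebraic subgroups
of a given dimension. This gives a common generalization of the
conjectures of Bogomolov and Zilber--Pink, for every subvariety of every
such abelian variety. We also prove a version which is uniform in the
subvariety and in a subgroup of finite rank.
\end{abstract}
\maketitle
\tableofcontents

\renewcommand{\theTheorem}{\Alph{Theorem}}
\section*{Introduction}

Let $A$ be an abelian variety over a field $K$ finitely generated over
$\QQ$. A symmetric ample line bundle $L$ on $A$ and a big polarization
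$\ov{B}$ of $K$ determine Moriwaki's canonical height
$\hh=\hh^{\ov{B}}_L$ on $A(\Kb)$ \cite{Mo1}. Over a number field it is the
N\'eron--Tate height. We set
\[
S_\epsilon=\{y\in A(\Kb)\mid \hh(y)\leq\epsilon\}
\quad\text{and}\quad
A^{\leq r}=\bigcup_{\dim H\leq r}H(\Kb),
\]
where $H$ runs over algebraic subgroups of $A_{\Kb}$, connected or not.
Subvarieties are closed and irreducible. For a subvariety $X$, let
$\langle X\rangle$ be the smallest translate of an abelian subvariety by a
torsion point which contains $X$.

Moriwaki's theorem \cite[Theorem~B]{Mo1}, which extends those of Ullmo
\cite{Ul} and Zhang \cite{Zh2}, says that $X=\langle X\rangle$ if
$X\cap S_\epsilon$ is Zariski dense in $X$ for all $\epsilon>0$. It is the
case $r=0$ of our main result.

\begin{Theorem}\label{thm:A}
Let $X$ be a subvariety of $A_{\Kb}$, and $r\geq0$ an integer. If
\[
X(\Kb)\cap(A^{\leq r}+S_\epsilon)
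\]
is Zariski dense in $X$ for every $\epsilon>0$, then
$\dim\langle X\rangle-\dim X\leq r$.
\end{Theorem}

One can apply Moriwaki's theorem to the image of $X$ in each quotient
$A/H$. The next theorem shows that one $\epsilon$ and one exceptional set
serve for all quotients at once. We fix a projective embedding of $A$.

\begin{Theorem}\label{thm:B}
For any integers $D,\rho\geq0$, there are $\epsilon>0$ and $D'$, depending
only on $A,L,\ov{B},D,\rho$ and the embedding, with the following
property. Let $X$ be a subvariety of $A_{\Kb}$ of degree at most $D$ which
lies in no translate of a proper abelian subvariety, and let
$\Gamma\subset A(\Kb)$ be a subgroup with
$\dim_{\QQ}\Gamma\otimes\QQ\leq\rho$. Then
\[
\bigcup_{X+H\neq A}X(\Kb)\cap\bigl(H(\Kb)+\Gamma+S_\epsilon\bigr),
\]
where $H$ runs over algebraic subgroups, lies in a hypersurface of degree
at most $D'$ which does not contain $X$.
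\end{Theorem}

The range of $H$ is the largest possible: if $X+H=A$, then
$X\cap(H+A_{tor})$ is already dense in $X$. In the same way that
Moriwaki's theorem contains the Manin--Mumford conjecture,
Theorem~\ref{thm:A} contains the conjecture of Zilber \cite{Zi} and Pink
\cite{Pi} for abelian varieties.

\begin{Corollary}\label{cor:C}
Let $Z$ be a closed subset of a complex abelian variety. Every irreducible
component $X$ of the Zariski closure of $\bigcup_{\dim H\leq r}Z\cap H$
satisfies $\dim\langle X\rangle-\dim X\leq r$.
\end{Corollary}

Let us compare these statements with earlier work. Corollary~\ref{cor:C} is
not new. Over $\Qb$ it is due to Habegger and Pila \cite{HP} for curves,
and the general case is the result of the recent preprint \cite{OA};
Barroero and Dill \cite{BD} reduced $\CC$ to $\Qb$. We do not use these
results. We have not compared our argument with that of \cite{OA}, and the
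two may overlap. Neighborhoods of $A^{\leq r}$ were studied over $\Qb$ by
R\'emond \cite{Re} and Viada \cite{Vi1,Vi2}. As far as we know, the earlier
results on such neighborhoods require $X$ to be a curve, or $X$ to be
non-degenerate, or the points to have bounded height. The part $H=0$ of
Theorem~\ref{thm:B} is ``Mordell--Lang plus Bogomolov'' \cite{Po,Mo2}; for
uniform results in that case, in which $A$ may vary too, see
\cite{GGK,LLY}.

For the proof, we split a generic sequence of points into components whose
heights grow at different rates, and we rescale the subgroups accordingly.
The unbounded components are treated by the method of Vojta \cite{Vo} and
Faltings \cite{Fa}, on a product of different varieties as in \cite{Di},
and with real homomorphisms and Ax's theorem as in \cite{Re}. That method
needs points of large height, so it does not reach the bounded component.
For this component we show that the product theorem makes the
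equidistribution argument of Ullmo and Zhang work in the presence of the
unbounded ones.

\renewcommand{\theTheorem}{\arabic{section}.\arabic{Theorem}}
\section{Preliminaries}

\subsection{Heights and homomorphisms}
Changing $L$, changing the big polarization, or passing to a finite
extension of $K$ alters $\hh$ by a bounded factor
\cite[Propositions~3.3.1 and 3.4.2]{Mo1}. So we may make these changes
freely, and we assume that all homomorphisms between the abelian varieties
under consideration are defined over $K$. Heights are Galois invariant and
satisfy Northcott's theorem \cite[Theorem~4.3]{Mo1}. Hence $\hh$ extends to
a positive definite quadratic form on $A(\Kb)\otimes\RR$.

We fix an embedding $\Kb\subset\CC$. An element $\phi$ of
$\Hom(A,A')_{\RR}=\Hom(A,A')\otimes\RR$ acts on $A(\Kb)\otimes\RR$, with
$\hh(\phi\xi)=O(|\phi|^2\hh(\xi))$. It also acts on complex Lie algebras.
We write $\rk\phi$ for its rank there, and $\phi(C)$ for the image of
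$\Lie C$, where $C$ is an abelian subvariety. Polarizations give hermitian
forms on the Lie algebras, and adjoints are given by the Rosati
construction. Thus the orthogonal projector with kernel $\phi(C)$ belongs
to $\End(A')_{\RR}$, and it is rational if $\phi$ is.

\subsection{Ultraproducts}
We work with sequences indexed by $n$ in a countable set with a
non-principal ultrafilter. Limits, $O$, $o$ and ``almost all $n$'' refer to
the ultrafilter, constants are independent of $n$, and $n$ is usually
omitted. The ultrapower of an algebraically closed field $F$ is denoted by
${}^*F$. A subvariety of $\PP^N$ over ${}^*F$ is the same as a sequence of
subvarieties of bounded degree over $F$, with the same dimension for almost
all $n$. A sequence of subsets $\Sigma_n\subset Z_n(F)$ is called
\emph{dense} in $Z$ if its ultraproduct is Zariski dense. This means that,
for each $D$ and almost all $n$, every form of degree $D$ vanishing on
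$\Sigma_n$ vanishes on $Z_n$. The \emph{locus} of a point over an
algebraically closed subfield is the smallest subvariety defined over that
subfield which contains the point.

We set $\Omega={}^*\Qb$. For a sequence $\eta\geq1$, the elements of Weil
height $O(\eta)$ form an algebraically closed subfield $\Omega(\eta)$. If
$\eta\to\infty$, so do the elements of height $o(\eta)$.

\subsection{Linear maps on tangent spaces}
Let $G=G_0\times\cdots\times G_k$ be a product of complex abelian
varieties, $Y=\prod Y_i$ a product of subvarieties, and $\phi$ a linear map
from $\Lie G$ to a hermitian vector space $V$. Let $\rk(\phi,Y)$ be the
maximum of $\dim\phi(T_yY)$ over smooth points $y$. For an abelian
subvariety $C$, let $Y/C$ be the image of $Y$ in $G/C$. We call $C$
\emph{split} if $C=\prod C_i$ with $C_i\subset G_i$.

\begin{Lemma}\label{lem:rank}
We have $\rk(\phi,Y)=\min_C\{\dim Y/C+\dim\phi(C)\}$, where $C$ runs over
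the split abelian subvarieties.
\end{Lemma}

\begin{proof}
The inequality $\leq$ is clear. Set $\rho=\rk(\phi,Y)$, and take a very
general $y\in Y$. Let $F$ be the local fiber through $y$ of
$\phi\circ\log$ on $Y$, let $Z$ be its Zariski closure, and let $C$ be the
abelian subvariety generated by $Z-y$. Ax's theorem \cite{Ax} says that
$\dim Z-\dim F\geq\dim C-\dim W$ whenever $F-y\subset\exp W$ for a subspace
$W\subset\Lie C$. Take $W=\ker\phi\cap\Lie C$. Since
$\dim F=\dim Y-\rho$ and $\dim Z\leq\dim Y-\dim Y/C$, we get
$\dim Y/C+\dim\phi(C)\leq\rho$.

It remains to make $C$ split. Let $a\in(\CC^\times)^{k+1}$ act on $\Lie G$
factorwise. It preserves each $T_yY$, so $\rk(\phi a,Y)=\rho$. Thus for
each $a$ there is a $C$ with
\[
\dim\phi(a\Lie C)\leq\rho-\dim Y/C.
\]
This is a Zariski closed condition on $a$, and there are countably many
$C$. Hence one $C$ works for all $a$. As all $a_i/a_{i+1}\to\infty$, the
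space $a\Lie C$ tends to $\Lie C'$, where $C'=\prod C_i$ and $C_i$ is the
identity component of the image of $C\cap(G_i\times\cdots\times G_k)$ in
$G_i$. By semicontinuity, $\dim\phi(C')\leq\rho-\dim Y/C$. The image of a
general $T_yY$ in $\Lie G/a\Lie C$ has dimension $\dim Y/C$ for all $a$, so
$\dim Y/C'\leq\dim Y/C$ as well.
\end{proof}

We say that $Y$ is \emph{$\phi$-stable} if
$\dim Y/C+\dim\phi(C)>\dim Y$ for every non-zero split $C$. In this case
$\rk(\phi,Y)=\dim Y$. For $0\leq\lambda<1$, let $\omega_\lambda$ be the
invariant $(1,1)$-form on $G\times G$ given by the hermitian form
\begin{equation}\label{eq:form}
(1-\lambda)\bigl(|\phi v|^2+|\phi\tilde v|^2\bigr)
+\lambda|\phi v+\phi\tilde v|^2 .
\end{equation}

\begin{Lemma}\label{lem:measure}
Allow $Y_1,\ldots,Y_k$ to be reducible but equidimensional, and assume that
every component of $Y$ is $\phi$-stable. Set $m=\dim Y$, and let
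$\nu_\lambda$ be the push-forward to $Y_0\times Y_0$ of the measure
$\omega_\lambda^{2m}$ on $Y\times Y$. Then $\nu_\lambda\neq0$. If
$\dim Y_0>0$, the $\nu_\lambda$ are not all proportional.
\end{Lemma}

\begin{proof}
The first assertion follows from $\rk(\phi,Y)=m$. Using local coordinates,
let $\tau(y)\in\bigwedge^mV$ be the image of the coordinate frame of
$T_yY$. Up to a constant, the density of $\omega_\lambda^{2m}$ at
$(y,\tilde y)$ is a polynomial in $\lambda$ with constant term
$|\tau(y)|^2|\tau(\tilde y)|^2$ and top term
$(-1)^m\lambda^{2m}|\langle\tau(y),\tau(\tilde y)\rangle|^2$. Consider the
semipositive hermitian operator
\[
R(y_0)=\int_{Y_1\times\cdots\times Y_k}\tau(y)\tau(y)^* .
\]
Suppose that the $\nu_\lambda$ are proportional. Then
\[
\tr\bigl(R(y_0)R(\tilde y_0)\bigr)=c\tr R(y_0)\tr R(\tilde y_0)
\]
for a constant $c$ and, by continuity, for all smooth $y_0,\tilde y_0$.
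Where $R\neq0$, set $R'=R/\tr R$. Then
$\tr\bigl((R'(y_0)-R'(\tilde y_0))^2\bigr)=c-2c+c=0$. So the image of
$R(y_0)$, which is the span of the vectors $\tau(y_0,y_1,\ldots,y_k)$, is
the same for all general $y_0$.

For $v\in T_{\tilde y_0}Y_0$, the exterior product with $\phi(v)$ kills the
image of $R(\tilde y_0)$. Hence it kills $\tau(y)$, that is,
$\phi(v)\in\phi(T_yY)$ for general $y$. These vectors $v$ span $\Lie C_0$,
where $C_0\neq0$ is generated by $Y_0-Y_0$. Thus $\phi$ modulo $\phi(C_0)$
has rank $m-\dim\phi(C_0)$ on a component $Y'$ of $Y$. By
Lemma~\ref{lem:rank}, there is a split $C$ with
$\dim Y'/C+\dim\phi(C+C_0)=m$. This contradicts stability for $C+C_0$.
\end{proof}

\section{Small sections and specialization of heights}

Over $\Qb$ we use adelic line bundles \cite{Zh1}, written additively. A sum
over places $v$ is taken over a large totally imaginary number field, with
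the weights $w_v$ of the absolute height. Intersection numbers are
normalized in the same way. A symmetric line bundle $M$ on an abelian
variety is rigidified, and $\ov{M}$ carries the canonical metric. It is nef
if $M$ is nef. For functions $f=(f_v)$ at the archimedean places,
$\ov{M}(f)$ has the metric $e^{-f_v}\|\cdot\|_v$. A \emph{$\QQ$-section} of
$M$ is a non-zero section $\sigma$ of some $qM$ with $q>0$, and we set
\[
h(\sigma)=\frac1q\sum_vw_v\log\sup\|\sigma\|_v .
\]
Yuan's inequality \cite[Theorem~2.2]{Yu} and Minkowski's theorem give the
following (see also \cite[Chapter~5]{YZ}).

\begin{Theorem}\label{thm:yuan}
Let $\ov{M}_1,\ov{M}_2$ be nef adelic $\QQ$-line bundles on a projective
variety of dimension $e$ over a number field, with $M_1-M_2$ big. Then, as
$\sigma$ runs over the $\QQ$-sections of $\ov{M}_1-\ov{M}_2$,
\[
\sup_\sigma\{-h(\sigma)\}\geq
\frac{\ov{M}_1^{e+1}-(e+1)\ov{M}_1^e\cdot\ov{M}_2}{(e+1)\vol(M_1-M_2)} .
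\]
\end{Theorem}

From now on, abelian varieties are embedded by complete linear systems of
fourth powers of symmetric ample line bundles. Then $[2^m]$ is given by a
tuple $Q$ of forms of degree $4^m$. If the variety is defined over
$\Omega(\eta)$, so is $Q$. The Nullstellensatz and Tate's telescoping sum
give, for a suitable normalization of $Q$,
\begin{equation}\label{eq:tate}
\sum_vw_v\sup\Bigl|\log\|X_0\|_v-\log|X_0|_v+4^{-m}\log|Q|_v\Bigr|
=O(4^{-m}\eta),
\end{equation}
with a constant independent of $m$. Here $|Q|_v$ is the maximum norm.

Next we choose the polarization. Let $d=\trdeg_{\QQ}K$. By the proof of
\cite[Proposition~3.1.1]{Mo1}, after enlarging $K$ there is a model $B$ of
$K$ which is finite over the $d$-th power of an elliptic scheme. Let
$\ov{H}$ be the pull-back of a symmetric ample line bundle with its
canonical metric. It is nef, $H$ is ample, and $\ov{H}^{d+1}=0$. The height
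$h=h_{\ov{H}}\geq0$ vanishes above torsion points. We take for $\ov{B}$ the
big polarization given by $\ov{H}(a)$, where $a$ is a large constant.

Let $U$ be a smooth open subset of $B_{\QQ}$ over which $A$ and its
embedding extend. Finitely many objects over $\Kb$ are defined over a
finite extension $K'$, and spread out over a model $U'\to U$ of $K'$. We
can then specialize them at $u\in U'(\Qb)$. On the fiber $A_u$, the Weil
height and $\hh$ differ by $O(1+h(u))$ \cite{Si}.

\begin{Lemma}\label{lem:special}
There is a constant $C$ such that the following hold for every $K'$.
\begin{enumerate}
\item There is a generic sequence $u_j\in U'(\Qb)$ with $h(u_j)=0$ and
$\limsup_j\hh(y(u_j))\leq C\hh(y)$ for all $y\in A(K')$. For a non-empty
open set $\mathcal{N}\subset U(\CC)$ and large $j$, the proportion of
conjugates of $u_j$ above $\mathcal{N}$ exceeds a positive constant
depending only on $\mathcal{N}$.
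\item Let $y,y_1,\ldots,y_l\in A(K')$ and $c_0,\ldots,c_l\geq0$. If
\[
\hh(y(u))\leq c_0(1+h(u))+\sum_ic_i\hh(y_i(u))
\]
on a non-empty Zariski open subset of $U'$, then
$\hh(y)\leq Cc_0+\sum_ic_i\hh(y_i)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We may assume $d>0$. Take a generic sequence $u_j$ above torsion points.
Let $\ov{D}$ be a $C^\infty$-hermitian line bundle on a generically smooth
model $B'\to B$ of $K'$. Write it as a difference of nef ones, apply
Theorem~\ref{thm:yuan} to $\ov{H}\pm t\ov{D}$, and let $t\to0$. We obtain
\begin{equation}\label{eq:limit}
\lim_jh_{\ov{D}}(u_j)=(\ov{D}\cdot\ov{H}^d)/(H^d\cdot B'_{\QQ}).
\end{equation}
In particular, the conjugates of $u_j$ are equidistributed for
$c_1(\ov{H})^d$, which has full support.

For $y\in A(K')$, let $\ov{D}_{y,m}$ be $4^{-m}$ times the pull-back of
$\mathcal{O}(1)$, with the Fubini--Study metric, by the map $2^my$ on a
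suitable $B'$. Its height at $u$ is $\hh(y(u))+O(4^{-m}(1+h(u)))$, and
\[
\hh(y)=\lim_m\ (\ov{D}_{y,m}\cdot\ov{H}(a)^d)/[K':K].
\]
Moreover,
\begin{equation}\label{eq:split}
\ov{D}\cdot\ov{H}(a)^d=\ov{D}\cdot\ov{H}^d+da\,(D\cdot H^{d-1}\cdot B'_{\QQ}).
\end{equation}
The last term is non-negative for $D=D_{y,m}$, so (1) follows.

For (2), let $\epsilon>0$. If $m$ is large, the height attached to
\[
\ov{D}=(c_0+\epsilon)\ov{H}(1)+\sum_ic_i\ov{D}_{y_i,m}-\ov{D}_{y,m}
\]
is non-negative on an open set. So $\ov{D}\cdot\ov{H}^d\geq0$ by
\eqref{eq:limit}. Also $D$ has non-negative degree on every curve meeting
that open set. Hence \eqref{eq:split} is non-negative. Now let $m\to\infty$
and $\epsilon\to0$.
\end{proof}

\section{A height inequality on products}

Let $F\neq0$ be a form over $\Qb$ of multidegree $(d_0,\ldots,d_k)$ on
$\prod\PP^{e_i}$. Its \emph{index} at a point is the least value of
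$\sum|\iota_i|/d_i$ over the exponents $\iota=(\iota_0,\ldots,\iota_k)$ in
its Taylor expansion there. We need Faltings' product theorem in the
following form.

\begin{Theorem}\label{thm:product}
Given $e_0,\ldots,e_k$ and $\epsilon>0$, there is a constant $C$ with the
following property. If $d_i\geq Cd_{i+1}>0$ for all $i$, there are non-zero
forms $R_i$ on $\PP^{e_i}$ with
\[
\deg R_i\leq C,\qquad d_ih(R_i)\leq C\Bigl(h(F)+\sum_jd_j\Bigr),
\]
such that $F$ has index less than $\epsilon$ wherever $\prod R_i\neq0$.
\end{Theorem}

\begin{proof}
Set $\epsilon'=\epsilon/(1+\sum e_i)$, and let $I_\alpha$ be the scheme
defined by the derivatives of $F$ of weight less than $\alpha$. By counting
dimensions, a point of $I_\epsilon$ lies on a common component $P$ of
$I_{j\epsilon'}$ and $I_{(j+1)\epsilon'}$ for some $1\leq j\leq\sum e_i$. By
\cite[Theorems~3.1 and 3.3]{Fa} (see also \cite{Ev}), $P=\prod P_i$, and
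the degrees and heights of the $P_i$ satisfy bounds of the stated shape.
Some $P_i$ is proper, and its Chow form gives a form vanishing on it with
such bounds.

It remains to bound the number of these $P$. Let $c_i$ be the codimension
of $P_i$, and $c=\sum c_i$. The equations of $I_{j\epsilon'}$ have index at
least $\epsilon'$ along $P$. Counting monomials of smaller weight in normal
coordinates, we see that $P$ has multiplicity at least
$\prod(\epsilon'd_i/c)^{c_i}$ in $I_{j\epsilon'}$. By B\'ezout's inequality
\cite[Proposition~2.3]{Fa}, the multiplicities of the $P$ with given $j$
and $(c_i)$ add up to at most $c!\prod d_i^{c_i}$. So there are at most
$c!(c/\epsilon')^c$ of them.
\end{proof}

In the rest of this section we fix the following data. Let
$s_0,\ldots,s_k$ be sequences of squares of positive integers with
$s_{i-1}=o(s_i)$, and let $\kappa$ be a sequence with
$1/s_0\leq\kappa\leq1$. Let $Z_i$ be a subvariety of dimension $e_i$ of an
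abelian variety $G_i$ embedded by $L_i$, all defined over
$\Omega(\kappa s_i)$. We set
\[
Z=\prod Z_i,\qquad e=\sum e_i,\qquad
\Delta=\prod[\sqrt{s_i}],\qquad \Lambda=\sum L_i/s_i .
\]
Applying $(\Delta^{-1})^*$ to an invariant $(e,e)$-form multiplies its
restriction to $Z$ by $\prod s_i^{-e_i}$. So this operation does not change
ratios of degrees of $Z$, nor normalized curvature measures on $Z$.

After linear changes of coordinates over $\QQ$, the first $e_i+1$
coordinates define finite morphisms $\pi_i:Z_i\to\PP^{e_i}$. The other
coordinates satisfy equations of integral dependence over
$\Omega(\kappa s_i)$. Hence the canonical metric of $L_i|_{Z_i}$ and the
pull-back of the maximum metric by $\pi_i$ differ by $O(\kappa s_i)$, in
the sense of \eqref{eq:tate}. It follows that
$\ov{L}_i^{e_i+1}\cdot Z_i=O(\kappa s_i)$. Therefore, if $M_0,\ldots,M_e$
are symmetric and nef, and $c\Lambda-M_j$ is nef for a constant $c$, then
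\begin{equation}\label{eq:inter}
0\leq\ov{M}_0\cdots\ov{M}_e\cdot Z\leq c^{e+1}\ov{\Lambda}^{e+1}\cdot Z
=O(\kappa)\,\Lambda^e\cdot Z .
\end{equation}

\begin{Proposition}\label{prop:height}
Let $c$ be a positive integer, and let $M$ be a sequence of symmetric
$\QQ$-line bundles on $\prod G_i$ with $c\Lambda-M$ ample. Let $f=(f_v)$ be
functions on $Z_0$ with $|f_v|\leq\kappa$ which are uniformly Lipschitz for
the Fubini--Study distance. Let $\sigma$ be a sequence of $\QQ$-sections of
$\ov{M}(f)|_Z$ with $h(\sigma)\leq c\kappa$. Then, for every constant
$\epsilon>0$, there are proper closed subsets $W_i\subset Z_i$ defined over
$\Omega(\kappa s_i)$ such that
\[
h_{\ov{M}(f)}(z)\geq-h(\sigma)-\epsilon
\]
for every $z\in Z(\Omega)$ with $z_i\notin W_i$ and $h(z_i)\leq cs_i$ for
all $i$.
\end{Proposition}

\begin{proof}
First we construct polydiscs. Fix $i$, and set $t_l=X_l/X_0$ on $Z_i$. For
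$l>e_i$, let $P_l(t_1,\ldots,t_{e_i};T)$ be the minimal polynomial of
$t_l$. Let $W_i'$ be the set where $X_0$ or some $\partial P_l/\partial T$
vanishes, and suppose $z_i\notin W'_i$. Then $\pi_i$ is \'etale at $z_i$.

Let $0<\theta_v\leq1$. Let $H_v\geq1$ bound the Taylor coefficients of the
$P_l$ at $z_i$, and let $b_v\leq1$ be a lower bound for the
$|\partial P_l/\partial T(z_i)|_v$. By the implicit function theorem, the
local inverse of $\pi_i$ is analytic on the open polydisc of radius
\[
r_{i,v}=\theta_v(b_v/C_vH_v)^2,
\]
and it moves each $t_l$ by less than $\theta_v$. Here $C_v$ is a constant,
equal to $1$ at finite places.

Fix $m$, and take $Q$ as in \eqref{eq:tate}. Choose $\theta_v$ so small
that such a move changes $Q(1,t)$ by at most $|Q(1,t(z_i))|_v$, and so that
$\theta_v\leq4^{-m}$ at archimedean places. All the numbers involved have
height $O(s_i)$. Thus we can arrange that
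\[
\sum_vw_v\log(1/r_{i,v})\leq C_ms_i ,
\]
with $C_m$ independent of $z$. On the product of these polydiscs, the
function $f_v-c\sum_is_i^{-1}\log\|X_{i,0}\|_v$ exceeds its value at $z$ by
at most a number $\beta_v$. By \eqref{eq:tate} and the Lipschitz condition,
$\sum w_v\beta_v\leq C4^{-m}$ with $C$ independent of $m$ and $z$.

Next we estimate a Taylor coefficient. Say $\sigma$ is a section of $qM$.
Let $\iota$ be the least exponent of $\sigma$ at $z$ for a monomial order
refining the weight $\sum s_i|\iota_i|$. Its coefficient $\sigma_\iota$ is
a non-zero element of the fiber of $qM$ at $z$. Let $\tau$ be a section of
$q'(c\Lambda-M)$, where $q'$ is a sufficiently divisible multiple of $q$.
Cauchy's inequality for the function
$\sigma^{q'/q}\tau/\prod X_{i,0}^{cq'/s_i}$ gives
\[
\log\frac{\|\sigma_\iota\|_v}{\sup\|\sigma\|_v}
+\frac{q}{q'}\log\frac{\|\tau(z)\|_v}{\sup\|\tau\|_v}
\leq\sum_i|\iota_i|\log\frac1{r_{i,v}}+q\beta_v .
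\]
The canonical metric of $c\Lambda-M$ is a uniform limit of roots of
pull-backs of the maximum metric. So for each $v$ we can choose $\tau$ to
make the second term arbitrarily close to $0$. Summing over $v$, we get
\begin{equation}\label{eq:liouville}
h_{\ov{M}(f)}(z)\geq-h(\sigma)-C_m\sum_i\frac{s_i|\iota_i|}{q}-C4^{-m}.
\end{equation}

Finally we bound $\iota$. By Theorem~\ref{thm:yuan} with $\ov{M}_2=0$,
there is a $\tau$ on $Z$ with $h(\tau)\leq\kappa$. Let $F$ be the norm of
$\sigma^{q'/q}\tau$ under $\pi=\prod\pi_i$. It has multidegree
$d_i=cq'\deg\pi/s_i$, and $\deg\pi$ is bounded. The coefficients of $F$ are
bounded by its maximum on the unit polydisc. Hence the comparison of
metrics preceding \eqref{eq:inter} gives $h(F)=O(q'\kappa)$. Also
$\sum d_i=O(q'\kappa)$. Since $\sigma^{q'/q}$ divides $\pi^*F$, the index
of $F$ at $\pi(z)$ is at least $\sum s_i|\iota_i|/(cq\deg\pi)$.

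Choose $m$ with $C4^{-m}\leq\epsilon/2$, and apply
Theorem~\ref{thm:product} to the factors of positive dimension. We get
forms $R_i$ over $\Omega(\kappa s_i)$ such that the middle term of
\eqref{eq:liouville} is at least $-\epsilon/2$ if no $R_i(\pi_i(z_i))$
vanishes. So we may take $W_i=W_i'\cup\{\pi_i^*R_i=0\}$.
\end{proof}

\section{The rank of an approximate relation}

The next proposition is the main step in the proof of Theorem~\ref{thm:A}.

\begin{Proposition}\label{prop:key}
Let $A=A_0\times\cdots\times A_k$ and
$x=(x_0,\ldots,x_k)\in A({}^*\Kb)$. Let $s_0=1,s_1,\ldots,s_k$ be sequences
of squares of positive integers with $s_{i-1}=o(s_i)$, and set
$\Delta=\prod[\sqrt{s_i}]$. We assume the following.
\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item $\hh(x_i)=O(s_i)$ for all $i$.
\item For $i\geq1$, the image of $x_i$ in a non-zero quotient of $A_i$
never has height $o(s_i)$.
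\item The image of $x_0$ in a non-zero quotient of $A_0$ is never a
$\Kb$-point.
\end{enumerate}
If $A''$ is an abelian variety over $K$ and $\phi\in\Hom(A,A'')_{\RR}$
satisfies $\hh(\phi\Delta^{-1}x)\to0$, then
$\rk\phi\leq\trdeg(x/\Kb)$.
\end{Proposition}

\begin{proof}
We write $x_{<i}=(x_0,\ldots,x_{i-1})$. For a split $C\subset A$, set
\[
\delta(C)=\sum_i\trdeg\bigl(x_i\bmod C_i\,/\,\Kb(x_{<i})\bigr),
\]
so that $\delta(0)=\trdeg(x/\Kb)$. Among the split subvarieties minimizing
$\delta(C)+\dim\phi(C)$, let $N$ have the largest dimension. If $N=A$, then
$\rk\phi\leq\delta(0)$ and we are done. We assume $N\neq A$ and derive a
contradiction.

Set $A_i'=A_i/N_i$ and $A'=\prod A'_i$, and let $x'$ be the image of $x$ in
$A'$. Compose $\phi$ with the orthogonal projector whose kernel is
$\phi(N)$. The result, again denoted by $\phi$, lies in
$\Hom(A',A'')_{\RR}$. By the choice of $N$,
\begin{equation}\label{eq:stable}
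\dim\phi(C)>\sum_i\trdeg\bigl(x_i'\,/\,\Kb(x_{<i},\,x_i'\bmod C_i)\bigr)
\end{equation}
for every non-zero split $C\subset A'$. If $Y_i$ is the locus of $x_i'$
over any algebraically closed field containing $\Kb(x_{<i})$, then
$\dim Y_i-\dim Y_i/C_i$ is at most the $i$-th term on the right. Thus
\eqref{eq:stable} says that all products of such loci are $\phi$-stable. We
choose $\phi_n\in\Hom(A',A'')_{\QQ}$ tending to $\phi$. By (a), we still
have $\hh(\phi_n\Delta^{-1}x')\to0$.

\begin{Claim}\label{claim:bottom}
$A_0'=0$.
\end{Claim}

Let $\mathbf{k}\subset{}^*\Kb$ be the algebraically closed field of
sequences of bounded degree over $K$. The locus $\mathcal{Z}$ of $x$ over
$\mathbf{k}$ is defined over a sequence of fields $K_n$ of bounded degree.
The orbits $O_n$ of $x_n$ under $\operatorname{Gal}(\Kb/K_n)$ are dense in
$\mathcal{Z}$, because the space of forms of given degree vanishing on
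$O_n$ is defined over $K_n$. Set
\[
G_i=A_0\times\cdots\times A_{i-1}\times A_i',
\]
and let $p_i$ be the projection which forgets $A_i'$. Let $Z_i$ be the
image of $\mathcal{Z}$ in $G_i$, that is, the locus of $(x_{<i},x_i')$ over
$\mathbf{k}$.

The variety $Z_0$ has a dense set of points of bounded height, and the
elements of bounded height form a subfield of ${}^*\Kb$. So the field of
definition of $Z_0$ consists of elements of bounded height and bounded
degree. By Northcott's theorem, $Z_0$ is defined over $\Kb$. If
$\dim Z_0=0$, the claim follows from (c). We therefore suppose
$\dim Z_0>0$.

\smallskip
\emph{Two measures.}
Subvarieties of bounded degree fall into finitely many algebraic
equivalence classes. So $Z_{i,n}$ is algebraically equivalent to a fixed
subvariety $Z_i^\circ$ for almost all $n$, with $Z_0^\circ=Z_0$. We may
assume that these are defined over $K$ and spread out flatly over $U$. The
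dimension of the image of a subvariety in a given quotient depends only on
its numerical class. Hence, if $Y_i$ is a very general complex fiber of
$p_i:Z_i^\circ\to p_i(Z_i^\circ)$, every component of $\prod Y_i$ is
$\phi$-stable by \eqref{eq:stable}. Note that $Y_0=Z_0$.

Set $Z=\prod(Z_i\times Z_i)$ and $e=\dim Z$, and define $Z^\circ$
similarly. For $0\leq\lambda<1$ and $\theta>0$, consider the nef symmetric
$\RR$-line bundle
\[
M_{\lambda,\theta}=M_\lambda+\theta P
\quad\text{on}\quad\prod(G_i\times G_i).
\]
Here $M_\lambda$ is pulled back from $A'\times A'$ and has the hermitian
form \eqref{eq:form}, and $P$ is the pull-back of a symmetric ample line
bundle by $p=\prod(p_i\times p_i)$. The push-forward to $Z_0\times Z_0$ of
the measure $c_1(\ov{M}_{\lambda,\theta})^e$ on $Z^\circ(\CC)$ is a
polynomial in $\lambda$ and $\theta$. Integration of an invariant form
along a cycle depends only on the homology class of the cycle. So, by
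Fubini's theorem, the coefficient of $\theta^{\dim p(Z^\circ)}$ is a
positive constant times the measure $\nu_\lambda$ of
Lemma~\ref{lem:measure}.

Consequently these push-forwards are non-zero and not all proportional. We
choose two rational pairs $(\lambda,\theta)$ for which the associated
probability measures $\mu^+$ and $\mu^-$ are different. The same
construction gives measures $\mu_b^\pm$ on the fiber above each
$b\in U(\CC)$, and they vary continuously. Thus there are a non-empty
relatively compact open set $\mathcal{N}\subset U(\CC)$, a constant
$c_1>0$, and a $C^\infty$-function $f$ with $|f|\leq1$ on the projective
space containing $A_0'\times A_0'$, such that
\begin{equation}\label{eq:gap}
\int f\,d\mu_b^+-\int f\,d\mu_b^-\geq c_1\qquad(b\in\mathcal{N}).
\end{equation}
Let $M^\pm$ be the $\QQ$-line bundles obtained from the two chosen
$M_{\lambda,\theta}$ by replacing $\phi$ with $\phi_n$, and then pulling
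back by $[\sqrt{s_i}]^{-1}$ on each $G_i\times G_i$.

\smallskip
\emph{Specialization.}
For each $n$ we specialize at a point $u_n$ far out in the sequence of
Lemma~\ref{lem:special}(1), keeping the same notation. We can ensure that:
\begin{itemize}
\item $\mathcal{Z}$ and the $Z_i$ remain irreducible, with the same Hilbert
functions, the orbits $O$ remain dense, and the algebraic equivalences
persist;
\item uniformly for $y\in O$, we have $\hh(y_i)=O(s_i)$ and
$\hh(\phi_n\Delta^{-1}y')\to0$, where $y'$ is the image of $y$ in $A'$;
\item the archimedean places having an embedding which sends $u_n$ above
$\mathcal{N}$ have total weight at least a constant $c_2>0$.
\end{itemize}
Indeed, for each $n$ the first item imposes only Zariski open conditions on
$u_n$, and in the second we use the Galois invariance of $\hh$. Now $G_i$
is defined over $\Omega(1)$ and, by density, $Z_i$ is defined over
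$\Omega(s_i)$. So $Z$ is as in \S3, with $\kappa=1$. The ratios
$((M^\pm)^e\cdot Z)/(\Lambda^e\cdot Z)$ have positive limits.

At each place in the third item, choose such an embedding. It gives a point
$b(v)\in\mathcal{N}$, and we use it to set $f_v=f$. At the other places we
set $f_v=0$. The normalized push-forward of $c_1(\ov{M}^\pm)^e$ at a place
of the first kind is $\mu^\pm_{b(v)}+o(1)$, uniformly in $v$, because $Z_i$
and $Z_i^\circ$ are homologous and $\phi_n\to\phi$.

\smallskip
\emph{The contradiction.}
Let $E$ be a fixed large multiple of the polarization of
$A_0'\times A_0'$, so that $\ov{E}(1\pm f)$ is nef. For a small rational
$t>0$, we apply Theorem~\ref{thm:yuan} to
\[
\ov{M}^\pm(\pm tf)=\bigl(\ov{M}^\pm+t\ov{E}(1\pm f)\bigr)-t\ov{E}(1).
\]
Expand in $t$ and use \eqref{eq:inter}. The constant term is non-negative,
and we obtain $\QQ$-sections $\sigma^\pm$ with
\[
-h(\sigma^\pm)\geq\pm t\sum_vw_v\int f_v\,d\mu^\pm_{b(v)}-Ct^2-o(1),
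\]
where $C$ is independent of $t$. We apply Proposition~\ref{prop:height} to
both sections, with $\epsilon=t^2$.

The set $O\times O$ is dense in the irreducible variety
$\mathcal{Z}\times\mathcal{Z}$, which maps onto each $Z_i\times Z_i$. So
there is a pair in $O\times O$ whose image $z\in Z$ avoids all the
exceptional sets. We have $h_{\ov{M}^\pm}(z)\to0$: the part coming from
$M_\lambda$ is small by the second item above, and the part coming from $P$
is $O(\sum s_{i-1}/s_i)$. When we add the two inequalities at $z$, the
terms in $f(z)$ cancel, and \eqref{eq:gap} gives
\[
0\geq c_1c_2t-(2C+2)t^2 .
\]
This is false for small $t$. Thus we get the claim.

\medskip
We return to the proof of the proposition. Since $A'\neq0$, there is a
$j\geq1$ with $A_j'\neq0$. We discard the previous specialization and make
a new one. Choose a positive sequence $\kappa\to0$ with
$\hh(\phi_n\Delta^{-1}x')\leq\kappa$, and set
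\[
g(u)=1+h(u)+\sum_i\frac{\hh(x_i(u))}{s_i}
+\frac{\hh(\phi_n\Delta^{-1}x'(u))}{\kappa}.
\]
By (a), (b) and Lemma~\ref{lem:special}(2), there is a constant $c_3>0$
such that, for almost all $n$, the inequality
$\hh(x_j'(u))\geq4c_3s_jg(u)$ holds on a Zariski dense set of $u$.

We may assume that the locus of $x$ over $\Kb$ is defined over $K$. Spread
it out to a scheme $\mathcal{X}$ over $U$, and enumerate both the indices
$n$ and the proper closed subsets of $\mathcal{X}$. Choose $u_n$ in the
above dense set so that $x_n(u_n)$ avoids those of the first $n$ closed
subsets which do not contain $x_n$. Specialization then defines a field
embedding $K(x)\to\Omega$, which we extend to $\Kb(x)$. Choose a square
integer $\gamma$ with $g(u_n)\leq\gamma\leq4g(u_n)$, and set
$s_i'=\gamma s_i$. For the heights on $\Omega$, we have
$\Kb\subset\Omega(\gamma)$ and
\begin{equation}\label{eq:new}
\hh(x_i)\leq s_i',\qquad\hh(x_j')\geq c_3s_j',\qquad
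\hh(\phi_n\Delta^{-1}x')\leq\kappa\gamma .
\end{equation}

For $i\geq1$, let $F_i\subset\Omega$ be the field of elements of height
$o(s_i')$. It contains $\Kb(x_{<i})$. Let $Y_i$ be the locus of $x_i'$ over
$F_i$, and set $Y=\prod_{i\geq1}Y_i$ and $e=\dim Y$. Finitely many elements
of $F_i$ suffice to define $A_i'$ and $Y_i$. So, after increasing $\kappa$
while keeping $\kappa\to0$, we have $\kappa s'_1\geq1$, and $A'_i$ and
$Y_i$ are defined over $\Omega(\kappa s_i')\subset F_i$. We are again in
the setting of \S3, now with the weights $s_1',\ldots,s_k'$.

Let $M=\gamma^{-1}(\phi_n\Delta^{-1})^*L''$, where $L''$ defines the height
on $A''$. By Claim~\ref{claim:bottom}, this is a line bundle on
$\prod_{i\geq1}A'_i$. Embed a countable field of definition of $Y$ in $\CC$
over $\Kb$. By \eqref{eq:stable} and Lemma~\ref{lem:rank}, we have
$\rk(\phi,Y)=e$. Hence $(M^e\cdot Y)/(\Lambda^e\cdot Y)$ has a positive
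limit. By Siu's inequality
\[
\vol\bigl((M-t\Lambda)|_Y\bigr)\geq(M^e-etM^{e-1}\Lambda)\cdot Y,
\]
the left side is at least a positive constant times $\Lambda^e\cdot Y$ for
a small rational $t>0$. Theorem~\ref{thm:yuan} and \eqref{eq:inter} now
give a $\QQ$-section $\sigma$ of $(\ov{M}-t\ov{\Lambda})|_Y$ with
$h(\sigma)\leq C\kappa$.

We apply Proposition~\ref{prop:height} with $f=0$ and $\epsilon=tc_3/2$.
Each $W_i$ is defined over $F_i$, so it does not contain $x_i'$. Therefore,
by \eqref{eq:new},
\[
\kappa-tc_3\geq h_{\ov{M}-t\ov{\Lambda}}(x')\geq-C\kappa-tc_3/2 .
\]
This contradicts $\kappa\to0$.
\end{proof}

\section{Bogomolov's conjecture modulo algebraic subgroups}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Translating by a torsion point, we may assume that $\langle X\rangle$ is an
abelian subvariety. There is a homomorphism $A\to\langle X\rangle$ which is
an isogeny on $\langle X\rangle$. Replacing $X$ by its image, we may assume
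$\langle X\rangle=A$. We have to show that $\dim A-r\leq\dim X$.

Since $X$ has only countably many subvarieties, there is a generic sequence
$x_n\in X(\Kb)$ with $x_n-y_n\in H_n$, where $\dim H_n\leq r$ and
$\hh(y_n)\to0$. The locus of $x=(x_n)$ over $\Kb$ is $X$.

For a sequence $s\geq1$, the $\psi\in\End(A)$ with $\hh(\psi x)=O(s)$ form
a saturated left ideal. So do the $\psi$ with $\psi x\in A(\Kb)$. These
ideals form a chain, which is therefore finite, and each of them is the
annihilator of an abelian subvariety. By Poincar\'e's reducibility theorem,
after an isogeny we have
\[
A=A^c\times A^v,\qquad A^v=A_0\times\cdots\times A_k,\qquad x=(p,x^v),
\]
where $p\in A^c(\Kb)$, and $x^v$ satisfies (a), (b) and (c) of
Proposition~\ref{prop:key} for suitable $s_i$. We let $\Delta$ act
trivially on $A^c$.

Let $\phi_n\in\End(A)_{\QQ}$ be the orthogonal projector with kernel
$\Delta^{-1}\Lie H_n$. Then $\phi_n\Delta^{-1}x_n=\phi_n\Delta^{-1}y_n$ in
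$A(\Kb)\otimes\RR$, and $\Delta^{-1}x$ has bounded height. So the projector
$\phi=\lim\phi_n$ satisfies
\[
\rk\phi\geq\dim A-r,\qquad\hh(\phi\Delta^{-1}x)\to0 .
\]
We note that $\phi(A^v)=\phi(A)$. Indeed, let $\pi$ be the orthogonal
projector with kernel $\phi(A^v)$. Then $\pi\phi$ factors through $A^c$,
and $\hh(\pi\phi p)=0$. As $p$ lies in no proper algebraic subgroup of
$A^c$, evaluation at $p$ is injective on $\Hom(A^c,A)_{\QQ}$, and hence on
$\Hom(A^c,A)_{\RR}$. Thus $\pi\phi=0$.

We eliminate $p$ by taking $m$ copies. On $\NN^m$ we use the product
ultrafilter, in which a property holds if it holds for almost all $n_1$,
for almost all $n_2$, and so on. Consider the point
$(x^v_{n_1},\ldots,x^v_{n_m})$ of $(A^v)^m$. Every weight of one copy is
negligible compared with each unbounded weight of the next. So this point
satisfies (a) and (b), with $A_0^m$ as the first factor. It also satisfies
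(c). For if $\sum_l\psi_l(x_{0,n_l})$ is constant and $l$ is the last index
with $\psi_l\neq0$, then fixing $n_1,\ldots,n_{l-1}$ shows that
$\psi_l(x_0)$ is constant, which is impossible.

The real homomorphism
\[
A^c\times(A^v)^m\to A^m,\qquad
(a,a_1,\ldots,a_m)\mapsto\bigl(\phi(a,a_l)\bigr)_l
\]
has rank $m\rk\phi$. Compose it with the orthogonal projector whose kernel
is the image of $\Lie A^c$. We get a real homomorphism on $(A^v)^m$, of
rank at least $m\rk\phi-\dim A^c$, to which Proposition~\ref{prop:key}
applies. Hence
\[
m(\dim A-r)-\dim A^c\leq m\dim X .
\]
Taking $m>\dim A^c$, we obtain the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Suppose that, for each $n$, the assertion fails with $\epsilon=1/n$ and
$D'=n$ for some $X_n$ and $\Gamma_n$. Let $\Sigma_n$ be the corresponding
union. Then the ultraproduct $\Sigma$ is Zariski dense in the subvariety
$X=(X_n)$ over ${}^*\Kb$. This $X$ is defined over an algebraically closed
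field $F$ of finite transcendence degree $t$ over $\Kb$. Fix
$m>t+\rho\dim A$. Since ultraproducts are countably saturated, we can choose
$x^1,\ldots,x^m\in\Sigma$ one after another so that $(x^1,\ldots,x^m)$ has
locus $X^m$ over $F$. Write
\[
x^l_n\in H^l_n+\gamma^l_n+S_{1/n},\qquad
\gamma_n^l\in\Gamma_n,\qquad X_n+H_n^l\neq A .
\]

The spaces $\Lie H_n^l$ define a subspace $\mathfrak{h}$ of
$\Lie A\otimes{}^*\Kb$, and no tangent space of $X$ at a smooth point maps
onto the quotient by $\mathfrak{h}$. Embed a countable field of definition
of $X$ and $\mathfrak{h}$ in $\CC$ over $\Kb$. Lemma~\ref{lem:rank} with
$k=0$ gives an abelian subvariety $C_l$ such that
\[
\dim X/C_l<\dim A/(C_l+H_n^l)\quad\text{for almost all }n .
\]

Let $x'$ be the image of $(x^1,\ldots,x^m)$ in $A'=\prod A/C_l$, and let
$X'$ be its locus over $\Kb$. Then $\dim X'\leq t+\sum\dim X/C_l$.
Moreover, $X'_F$ contains $\prod X/C_l$, so $\langle X'\rangle=A'$. The
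points $\gamma_n^1,\ldots,\gamma_n^m$ satisfy $m-\rho$ independent
relations over $\ZZ$. Hence $(\gamma^l_n)_l$ lies in an algebraic subgroup
of $A^m$ of dimension at most $\rho\dim A$. Therefore, up to a point of
height $o(1)$, the point $x_n'$ lies in an algebraic subgroup of $A'$ of
codimension at least
\[
\sum_l(\dim X/C_l+1)-\rho\dim A>\dim X' .
\]
This contradicts Theorem~\ref{thm:A} for $X'$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
The union of the sets $X\cap H$ with $\dim H\leq r$ is dense in $X$. Choose
a finitely generated field $K\subset\CC$ over which $X$ and the abelian
variety $A$ are defined. Every $H$ is defined over $\Kb$, so
$X(\Kb)\cap A^{\leq r}$ is dense in $X$. Now apply Theorem~\ref{thm:A}.
\end{proof}

\begin{Remark}
Our constants are ineffective. We do not prove that $\epsilon$ and $D'$ in
Theorem~\ref{thm:B} can be chosen independently of $A$, and we do not treat
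abelian schemes. In particular, the relative Bogomolov conjecture does not
follow. The obstacle is that \S4 adds points which move independently on
different factors, and this requires a fixed abelian variety.
\end{Remark}

\end{document}
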